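\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem*{theoremNN}{Theorem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\rest}{\upharpoonright}

\begin{document}

\title[The Hrushovski property and automatic continuity]{The Hrushovski property and automatic continuity without generic elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{(primary) 22F50, 54H11, (secondary) 03C35, 03E15, 20B27}

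\begin{abstract}
We prove that the automorphism group of every $G$-finite $\omega$-categorical structure with the Hrushovski property has the small index property, the automatic continuity property and the Bergman property. No amalgamation of automorphisms and no independence relation is assumed. The theorem holds for all Roelcke precompact, $G$-finite closed permutation groups with the Hrushovski property, and it applies to groups none of whose open subgroups has ample generics.

We also show that none of these three hypotheses can be omitted.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the extent to which the algebraic structure of the automorphism group of a countable structure determines its topology, and about the part played in this by extensions of partial automorphisms.

A Polish group has the \emph{small index property} if all its subgroups of index less than $2^{\aleph_0}$ are open. It has the \emph{automatic continuity property} if all its homomorphisms into separable topological groups are continuous. The standard proof of these properties, due to Hodges, Hodkinson, Lascar and Shelah \cite{HHLS} and to Kechris and Rosendal \cite{KeRo}, uses ample generics, that is, comeager orbits of the diagonal conjugation actions. Ample generics, in turn, are usually obtained from two ingredients. One is the \emph{Hrushovski property}: finitely many finite partial automorphisms always extend to automorphisms of a common finite substructure. The other is an amalgamation property for finite structures equipped with automorphisms.

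The first ingredient was established by Hrushovski \cite{Hr} for graphs, and later for many other classes by Herwig \cite{He}, Herwig and Lascar \cite{HeLa}, Solecki \cite{So}, Siniora and Solecki \cite{SiSo}, and Hubi\v{c}ka, Kone\v{c}n\'y and Ne\v{s}et\v{r}il \cite{HKN}. The second one does not follow from the first. Two-graphs have the Hrushovski property but no amalgamation with automorphisms \cite{EHKN}. Malicki \cite{Ma1} showed that all ultrametric spaces have a version of the Hrushovski property, and that their isometry groups satisfy a dichotomy: either arbitrarily small open subgroups have ample generics, or no open subgroup has a comeager conjugacy class. The criteria for automatic continuity that do not require ample generics, found by Sabok \cite{Sa} and simplified in \cite{Ma2} and \cite{RoSu}, still combine the Hrushovski property with a form of independent amalgamation.

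We show that for $\omega$-categorical structures the second ingredient is not needed. Call a permutation group \emph{$G$-finite} if the pointwise stabilizer of each finite set has a smallest open subgroup of finite index. This familiar condition excludes infinite profinite quotients of open subgroups, which are the source of the classical counterexamples to the small index property (see \cite{Mac}). Our main result (Theorem \ref{th:main}) says that \emph{every Roelcke precompact, $G$-finite closed permutation group with the Hrushovski property has the small index property, the Steinhaus property, and hence automatic continuity, and the Bergman property.} Automorphism groups of $\omega$-categorical structures are Roelcke precompact, so the theorem covers all $G$-finite $\omega$-categorical structures with the Hrushovski property (Corollary \ref{co:cat}). For these structures it confirms the conjecture of Lascar \cite{La} that a subgroup of countable index contains all automorphisms that are strong over some finite set.

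The theorem cannot be derived from ample generics. We give a group satisfying its hypotheses in which no open subgroup has even a dense diagonal conjugacy class of pairs (Corollary \ref{co:two}). Moreover, the theorem becomes false if any one of its three hypotheses is removed (Proposition \ref{pr:sharp}). We do not settle Lascar's conjecture for $\omega$-categorical structures outside the above class.

The proof replaces conjugacy with mixing in finite groups. We first observe that the finite extensions given by the Hrushovski property can be chosen so that their automorphisms act on tuples with no non-trivial representations of small dimension (Lemma \ref{le:witness}). A second moment estimate then shows that any finite matrix $(h_{ij})$ of elements of a suitable open subgroup is approximated by alternating products of seven factors, each depending only on $i$ or only on $j$ (Lemma \ref{le:dense}). The length of the product is independent of the size of the matrix. This allows us to factor a matrix indexed by the Cantor set (Theorem \ref{th:cantor}), and the pigeonhole principle does the rest.

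Several ideas are borrowed. Building a binary tree of automorphisms out of a sequence of elements that avoid a subgroup goes back to \cite{HHLS}. The use of the minimal dimension of a representation to obtain mixing is due to Gowers \cite{Go}, and alternating products in finite quasirandom groups were studied by Gowers and Viola \cite{GoVi}. Lemma \ref{le:const} is a finite counterpart of the fact that finite-dimensional unitary representations of oligomorphic groups have finite image (see \cite{Ts}).

\section{Terminology and basic facts}

Throughout, $M$ is a countable set, $\Sym(M)$ carries the topology of pointwise convergence, and $G$ is a closed subgroup of $\Sym(M)$. It acts on finite tuples coordinatewise. We say that $g$ \emph{preserves} a set $A$ if $g[A]=A$. For a finite $A \subseteq M$, the pointwise stabilizer of $A$ is denoted by $G_A$. These subgroups form a neighborhood basis at the identity.

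The group $G$ has the \emph{Hrushovski property} if for all $g_1, \ldots, g_r \in G$ and every finite $A \subseteq M$ there exist a finite $B \supseteq A$ and $h_1, \ldots, h_r \in G$ such that each $h_i$ preserves $B$ and agrees with $g_i$ on $A$. A structure has the Hrushovski property if its automorphism group does. For the limit of a Fra\"{\i}ss\'e class of finite relational structures, this is the usual extension property for partial automorphisms of the class.

The group $G$ is \emph{Roelcke precompact} if for every open subgroup $V$ there is a finite $K \subseteq G$ with $G=VKV$. By the Ryll-Nardzewski theorem, this holds for automorphism groups of countable $\omega$-categorical structures. If $G$ is Roelcke precompact, then each $G_A$ has finitely many orbits on $G.b$ for every tuple $b$, because these orbits correspond to double cosets. By induction on $n$ we get:
\begin{equation}
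\label{eq:orbits}
\text{every open subgroup of $G$ has finitely many orbits on } (G.b)^n .
\end{equation}

Suppose that $G$ is $G$-finite, and let $G^0_A$ denote the smallest open subgroup of finite index in $G_A$. Then $G^0_A$ has no proper open subgroups of finite index, and $gG^0_Ag^{-1}=G^0_{g[A]}$. In particular,
\begin{equation}
\label{eq:normal}
\text{every $g \in G$ that preserves $A$ normalizes } G^0_A .
\end{equation}

A set $W \subseteq G$ is \emph{countably syndetic} if countably many of its left translates cover $G$. The group $G$ is \emph{Steinhaus with exponent $k$} if $W^k$ is a neighborhood of the identity for every symmetric, countably syndetic $W$. We will use the following result from \cite{RoSo}.

\begin{theoremNN}
Every homomorphism from a Steinhaus topological group into a separable topological group is continuous.
\end{theoremNN}

Finally, $G$ has the \emph{Bergman property} if, whenever $G$ is the union of an increasing sequence of sets $W_n$, we have $G=W_n^k$ for some $n$ and $k$.

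\section{Quasirandom actions}

Let $\Gamma$ be a finite group acting transitively on a set $Y$. We say that $Y$ is \emph{$D$-quasirandom} if every non-trivial irreducible subrepresentation of the permutation representation $\CC^Y$ has dimension at least $D$. The symbol $\EE$ denotes the average over a finite set.

\begin{lemma}
\label{le:mix}
Let $\Lambda$ be a finite group acting on a set $Z$, and let $\Gamma$ be a normal subgroup of $\Lambda$. Let $S$ be a finite set, let $Q$ and $P_j, R_j$, $j \in S$, be cosets of $\Gamma$ in $\Lambda$, and let $z_j \in Z$. Suppose that each of the $\Gamma$-orbits
\[ Y_j=R_jQP_j.z_j \]
is $D$-quasirandom, and that $O \subseteq \prod_j Y_j$ has density $\mu>0$. Choose $p_j \in P_j$ and $r_j \in R_j$ uniformly and independently. Then, with probability at least $1-1/(D\mu)$, there exists $q \in Q$ such that
\[ (r_jqp_j.z_j)_{j \in S} \in O. \]
\end{lemma}

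\begin{proof}
Let $f$ be the characteristic function of $O$. We regard it as a vector in $\bigotimes_j \CC^{Y_j}$, with the inner product given by the uniform probability measure, so that $\|f\|^2=\mu$. Put
\[ \phi(p,r)=\EE_{q \in Q} \, f\big((r_jqp_j.z_j)_j\big). \]
For fixed $q$ and $r$, the points $y_j=r_jqp_j.z_j$ are independent and uniformly distributed in the sets $Y_j$. Hence $\EE \phi=\mu$.

To compute $\EE \phi^2$, take independent $q,q' \in Q$. Then $g=q'q^{-1}$ is uniformly distributed in $\Gamma$, and $r_jq'p_j.z_j=r_jgr_j^{-1}.y_j$. Averaging first over $p$, and then over $r$, we obtain
\begin{equation}
\label{eq:second}
\EE \phi^2=\EE_{g \in \Gamma} \Big\langle \Big( \bigotimes_j T_{j,g} \Big) f, f \Big\rangle,
\end{equation}
where $T_{j,g}$ is the operator on $\CC^{Y_j}$ given by
\[ (T_{j,g}e)(y)=\EE_{r \in R_j} \, e(rgr^{-1}.y). \]

Fix $\rho_j \in R_j$. As $r$ ranges over $R_j=\Gamma\rho_j$, the element $rgr^{-1}$ ranges uniformly over the $\Gamma$-conjugacy class of $\rho_jg\rho_j^{-1}$. By Schur's lemma, $T_{j,g}$ acts on an irreducible subrepresentation of dimension $d$ and character $\chi$ as a scalar of modulus $|\chi(\rho_jg\rho_j^{-1})|/d \leq 1$. Since $\EE_g |\chi(g)|^2=1$, the average of this modulus over $g \in \Gamma$ is at most $1/d$.

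Decompose each $\CC^{Y_j}$ into an orthogonal sum of irreducible subrepresentations. By transitivity, the only trivial summand consists of the constant functions. Take the resulting orthogonal decomposition of the tensor product. The operator $\EE_g \bigotimes_j T_{j,g}$ is the identity on the constants, and on every other summand it is a scalar of modulus at most $1/D$. Therefore (\ref{eq:second}) gives
\[ \EE \phi^2 \leq \mu^2+\mu/D. \]
By Chebyshev's inequality, the probability that $\phi=0$ is at most $1/(D\mu)$.
\end{proof}

\section{Extending partial automorphisms quasirandomly}

In this section and the next one, $G$ is Roelcke precompact, $G$-finite, and has the Hrushovski property.

\begin{lemma}
\label{le:const}
Let $U=G^0_A$ for a finite $A \subseteq M$, let $X=U.b$ for a tuple $b$, and let $D \in \NN$. There exists a finite $\Phi_0 \subseteq X$ with the following property. Suppose that $\Phi_0 \subseteq \Phi \subseteq X$, and that $\xi$ maps $\Phi$ into a Hilbert space of dimension less than $D$ so that $\|\xi(x)-\xi(y)\|$ depends only on the $U$-orbit of $(x,y)$. Then $\xi$ is constant.
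\end{lemma}

\begin{proof}
By (\ref{eq:orbits}), the number $s$ of $U$-orbits on $X^2$ is finite. In a complex Hilbert space of dimension less than $D$, a set with only one non-zero distance has at most $2D$ points. By Ramsey's theorem, there is $N=N(s,D)$ such that a set in such a space with at most $s$ distances has at most $N$ points.

Suppose that $E$ is a $U$-invariant equivalence relation on $X$ with at most $N$ classes. The stabilizer in $U$ of the class of $b$ is open and has finite index, so it equals $U$. Thus $E=X^2$. It follows that every $U$-invariant relation $E \subsetneq X^2$ fails to be an equivalence relation with at most $N$ classes, and this failure is witnessed by a finite subset of $X$. There are only finitely many such relations. Let $\Phi_0$ contain a witness for each of them.

Given $\Phi$ and $\xi$, let $E$ be the union of the $U$-orbits of those pairs $(x,y) \in \Phi^2$ for which $\xi(x)=\xi(y)$. By the assumption on $\xi$, the restriction of $E$ to $\Phi$ is exactly the relation $\xi(x)=\xi(y)$, and $\xi$ has at most $N$ values. By the choice of $\Phi_0$, we get $E=X^2$.
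\end{proof}

The next lemma is the strengthening of the Hrushovski property that we need.

\begin{lemma}
\label{le:witness}
Let $A \subseteq F \subseteq M$ be finite sets such that $G_F \leq U=G^0_A$, and let $b$ be a tuple enumerating $F$. Let $T \subseteq G$ be a finite set of elements preserving both $A$ and $F$, let $L \subseteq U$ be finite, and let $D \in \NN$. There exist a finite $B \supseteq F$, a group $\Gamma \leq \Sym(B)$, and elements $\tilde t \in tG_F$, for $t \in T$, such that
\begin{enumerate}
\item every element of $\Gamma$ is the restriction of an element of $U$,
\item each $\tilde t$ preserves $B$, and $\tilde t \rest B$ normalizes $\Gamma$,
\item the orbit $Y=\Gamma.b$ contains $u.b$ for every $u \in L$,
\item $Y$ is $D$-quasirandom.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X=U.b$. Let $\Phi_0$ be given by Lemma \ref{le:const}, enlarged so that it contains $b$ and $u.b$ for all $u \in L$. By the Hrushovski property, there are a finite set $C$ containing all coordinates of the tuples in $\Phi_0$, and elements $t' \in tG_F$, for $t \in T$, that preserve $C$. Let $\Phi$ be the set of all tuples in $X$ with coordinates in $C$.

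For any two pairs in $\Phi^2$ lying in the same $U$-orbit, fix an element of $U$ that maps the first pair to the second. Apply the Hrushovski property to the set $C$, to these finitely many elements, and to the elements $t'$. We obtain a finite $B \supseteq C$, and elements of $G$ that preserve $B$ and agree with the given ones on $C$. Let $\tilde t$ be the element obtained from $t'$. The elements obtained from members of $U$ still belong to $U$, because $G_C \leq G_F \leq U$.

Let $\Delta$ be the group of restrictions to $B$ of those elements of $U$ that preserve $B$. Define
\[ \Sigma=\{ \gamma \in \Delta: \gamma.x \in \Phi \text{ for some } x \in \Phi \}, \]
and let $\Gamma$ be the group generated by $\Sigma$. Point (1) is clear. By the construction,
\begin{equation}
\label{eq:pairs}
\text{pairs in $\Phi^2$ that lie in one $U$-orbit lie in one $\Gamma$-orbit.}
\end{equation}
Applying this to pairs of the form $(x,x)$, we see that $\Phi \subseteq Y$. This gives Point (3).

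We prove Point (2). An element $\gamma \in \Delta$ belongs to $\Sigma$ if and only if there is $u \in U$ such that both $u[F]$ and $\gamma u[F]$ are contained in $C$. The element $\tilde t$ preserves $A$, $F$, $C$ and $B$. By (\ref{eq:normal}), it normalizes $U$, so its restriction to $B$ normalizes $\Delta$. If $u$ witnesses that $\gamma \in \Sigma$, then $\tilde t u \tilde t^{-1}$ witnesses that the conjugate of $\gamma$ by $\tilde t \rest B$ is in $\Sigma$. Thus $\tilde t \rest B$ normalizes $\Gamma$.

To prove Point (4), let $\HH \subseteq \CC^Y$ be a $\Gamma$-invariant subspace of dimension less than $D$. For $y \in Y$, let $\xi(y)$ be the orthogonal projection to $\HH$ of the characteristic function of $\{y\}$. The map $\xi$ is $\Gamma$-equivariant, and its values span $\HH$. By (\ref{eq:pairs}) and Lemma \ref{le:const}, $\xi$ is constant on $\Phi$, with value $\xi(b)$. Every $\gamma \in \Sigma$ maps a point of $\Phi$ into $\Phi$, so it fixes $\xi(b)$. Hence $\Gamma$ fixes $\xi(b)$, the map $\xi$ is constant on $Y$, and $\Gamma$ acts trivially on $\HH$.
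\end{proof}

\section{Main results}

A \emph{system} over a set $S$ is a tuple $x=(x^1, \ldots, x^7)$ of maps $x^k:S \rightarrow G$. It defines a matrix $w_x:S \times S \rightarrow G$ by
\[ w_x(i,j)=x^7(j)\,x^6(i)\,x^5(j)\,x^4(i)\,x^3(j)\,x^2(i)\,x^1(j). \]
We say that $x$ \emph{preserves} $A$ if all the elements $x^k(i)$ do. For systems $x,t$ over $S$, we write $x \sim_A t$ if $x^k(i) \in t^k(i)G^0_A$ for all $k$ and $i$. If $t$ preserves $A$ and $x \sim_A t$, then $x$ preserves $A$, and, by (\ref{eq:normal}),
\begin{equation}
\label{eq:coset}
w_x(i,j) \in w_t(i,j)G^0_A \quad \text{for all } i,j \in S.
\end{equation}
The main technical lemma says that, up to approximation, (\ref{eq:coset}) is the only restriction on the matrix $w_x$.

\begin{lemma}
\label{le:dense}
Let $S$ be a finite set, and let $t$ be a system over $S$ preserving a finite set $A$. Suppose that $h(i,j) \in w_t(i,j)G^0_A$ for all $i,j \in S$. Then for every finite $F \subseteq M$ there exists a system $x \sim_A t$ such that $w_x(i,j)$ agrees with $h(i,j)$ on $F$ for all $i,j \in S$.
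\end{lemma}

\begin{proof}
Put $U=G^0_A$. By (\ref{eq:coset}), we are free to replace $t$ with any system $t' \sim_A t$. First enlarge $F$ so that $A \subseteq F$ and $G_F \leq U$. Using the Hrushovski property, enlarge $F$ again and replace $t$ so that $t$ preserves $F$. Let $b$ enumerate $F$. By (\ref{eq:orbits}), the number $N$ of $U$-orbits on $(G.b)^S$ is finite. Fix $D>N|S|$.

By (\ref{eq:normal}), we can write $h(i,j)=u_{ij}w_t(i,j)$ with $u_{ij} \in U$. Apply Lemma \ref{le:witness} to the set $T$ of all $t^k(i)$ and the set $L$ of all $u_{ij}$, to get $B$, $\Gamma$ and $Y$. Replace each $t^k(i)$ with the corresponding element given by that lemma. This does not change the restriction of $w_t(i,j)$ to $F$, which is a permutation of $F$.

Let $\Lambda \leq \Sym(B)$ be generated by $\Gamma$ and the restrictions of the elements $t^k(i)$. Then $\Gamma$ is normal in $\Lambda$. For $\lambda \in \Lambda$, the set $\lambda.Y$ is a $D$-quasirandom $\Gamma$-orbit, because conjugation by $\lambda$ is an automorphism of $\Gamma$. By Point (3) of Lemma \ref{le:witness}, $u_{ij}$ agrees on $F$ with an element of $\Gamma$. Therefore
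\begin{equation}
\label{eq:end}
h(i,j).b \in w_t(i,j).Y .
\end{equation}
Define cosets $T^k(i)=(t^k(i) \rest B)\Gamma$, and $\Gamma$-orbits
\[ Y_{ij}=t^4(i)\,t^3(j)\,t^2(i)\,t^1(j).Y . \]
For each $i \in S$, the set $\prod_j Y_{ij}$ is contained in $(G.b)^S$. So there is a $U$-orbit $O_i$ whose intersection with $\prod_j Y_{ij}$ has density at least $1/N$ in this product.

\medskip

\emph{Claim.} There exist $x^k(i) \in T^k(i)$, for $k \neq 4$ and $i \in S$, such that for every $i \in S$ both
\begin{align*}
\alpha_i&=\big(t^4(i)\,x^3(j)\,x^2(i)\,x^1(j).b\big)_{j \in S}, \\
\beta_i&=\big(x^5(j)^{-1}x^6(i)^{-1}x^7(j)^{-1}h(i,j).b\big)_{j \in S}
\end{align*}
belong to $O_i$.

\medskip

\emph{Proof of the claim.} Choose $x^1(j) \in T^1(j)$ and $x^3(j) \in T^3(j)$, $j \in S$, uniformly and independently. For a fixed $i$, apply Lemma \ref{le:mix} with
\[ P_j=T^1(j), \quad Q=T^2(i), \quad R_j=T^3(j), \quad z_j=b, \]
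and with the set $t^4(i)^{-1}.\big(O_i \cap \prod_j Y_{ij}\big)$. The probability that no $x^2(i) \in T^2(i)$ gives $\alpha_i \in O_i$ is at most $N/D$. As $N|S|/D<1$, some choice of $x^1$ and $x^3$ works for all $i \in S$ at once. Fix it, and choose the elements $x^2(i)$ accordingly.

The elements $x^5(j)$, $x^6(i)$, $x^7(j)$ are found in the same way. This time we apply Lemma \ref{le:mix} with
\[ P_j=T^7(j)^{-1}, \quad Q=T^6(i)^{-1}, \quad R_j=T^5(j)^{-1}, \quad z_j=h(i,j).b, \]
and with the set $O_i \cap \prod_j Y_{ij}$. Note that $R_jQP_j.z_j=Y_{ij}$ by (\ref{eq:end}), and that $P_j$ and $R_j$ do not depend on $i$. The claim is proved.

\medskip

By Point (1) of Lemma \ref{le:witness}, each $x^k(i)$, $k \neq 4$, extends to an element of $t^k(i)U$, which we denote by the same symbol. Since $\alpha_i$ and $\beta_i$ lie in one $U$-orbit, there is $u_i \in U$ with $u_i.\alpha_i=\beta_i$. Put $x^4(i)=u_it^4(i)$, which belongs to $t^4(i)U$ by (\ref{eq:normal}). Then $x \sim_A t$, and the $j$-th coordinate of the equality $u_i.\alpha_i=\beta_i$ says that $w_x(i,j).b=h(i,j).b$.
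\end{proof}

\begin{corollary}
\label{co:step}
Let $S$, $t$, $A$ and $h$ be as in Lemma \ref{le:dense}. For every open subgroup $V \leq G$ and every $m \in M$, there exist a finite $A' \supseteq A \cup \{m\}$ and a system $x \sim_A t$ such that $x$ preserves $A'$, and $w_x(i,j) \in h(i,j)V$ for all $i,j \in S$.
\end{corollary}

\begin{proof}
The set of systems $x \sim_A t$ with $w_x(i,j) \in h(i,j)V$ for all $i,j$ is open in $(G^S)^7$, and it is non-empty by Lemma \ref{le:dense}. So it contains all systems that agree with some fixed system on some finite set, which we may take to contain $A \cup \{m\}$. By the Hrushovski property, one of these systems preserves a larger finite set $A'$.
\end{proof}

We now pass from finite matrices to a matrix indexed by the Cantor set. For distinct binary sequences $\sigma,\tau$ of the same length, let $\delta(\sigma,\tau)$ be the least $n$ with $\sigma(n) \neq \tau(n)$.

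\begin{theorem}
\label{th:cantor}
Let $N_n$, $n \in \NN$, be subsets of $G$ none of which is a neighborhood of the identity. There exist elements $g_n \in G \setminus N_n$, and maps $p^1, \ldots, p^{12}:2^\NN \rightarrow G$, such that for all distinct $\sigma,\tau \in 2^\NN$
\[ g_{\delta(\sigma,\tau)}=d_{12}\,d_{11}^{-1}\,d_{10}\,d_9^{-1} \cdots d_2\,d_1^{-1}, \quad \text{where } d_k=p^k(\tau)^{-1}p^k(\sigma). \]
\end{theorem}

\begin{proof}
Let $M=\{m_n: n \in \NN\}$, and let $2^n$ denote the set of binary sequences of length $n$. Once $g_0, \ldots, g_{n-1}$ are chosen, define $c_n:2^n \times 2^n \rightarrow G$ by $c_n(s,s)=1$, and $c_n(s,s')=g_{\delta(s,s')}$ for $s \neq s'$. Together with the elements $g_n$, we construct finite sets $A_n,B_n$ and systems $x_n,y_n$ over $2^n$ such that
\begin{enumerate}
\item[(a)] $x_n$ preserves $A_n$, and $y_n$ preserves $B_n$,
\item[(b)] $w_{x_n}(s,s') \in w_{y_n}(s,s')\,c_n(s,s')\,G^0_{A_n}$ for all $s,s' \in 2^n$,
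\item[(c)] $A_n \cup \{m_n\} \subseteq A_{n+1}$, and $B_n \cup \{m_n\} \subseteq B_{n+1}$,
\item[(d)] for $s \in 2^{n+1}$ and every $k$, the element $x^k_{n+1}(s)$ agrees with $x^k_n(s \rest n)$ on $A_n$, and $y^k_{n+1}(s)$ agrees with $y^k_n(s \rest n)$ on $B_n$.
\end{enumerate}

Let $A_0=B_0=\emptyset$, and let $x_0,y_0$ consist of identity elements. Suppose that stage $n$ has been completed. As $G^0_{A_n}$ is open, we can choose $g_n \in G^0_{A_n} \setminus N_n$. Put $c=c_{n+1}$, and define systems $x,y$ over $2^{n+1}$ by
\[ x^k(s)=x_n^k(s \rest n), \quad y^k(s)=y^k_n(s \rest n). \]
In the following formulas the arguments $(s,s') \in 2^{n+1} \times 2^{n+1}$ are omitted. The element $c(s,s')$ differs from $c_n(s \rest n,s' \rest n)$ only if $\delta(s,s')=n$, and then the former is $g_n$ and the latter is $1$. Hence Condition (b) gives
\[ w_y\,c \in w_x\,G^0_{A_n}. \]

Apply Corollary \ref{co:step} to $x$, $A_n$, the matrix $w_y\,c$, the point $m_n$, and the intersection $V$ of the finitely many groups $c^{-1}G^0_{B_n}c$. We get $A_{n+1}$ and $x_{n+1}$ with $w_{x_{n+1}} \in w_y\,c\,V$. It follows that
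\[ w_{x_{n+1}}\,c^{-1} \in w_y\,G^0_{B_n}. \]
So we can apply Corollary \ref{co:step} to $y$, $B_n$, the matrix $w_{x_{n+1}}\,c^{-1}$, the point $m_n$, and the intersection $V'$ of the groups $c\,G^0_{A_{n+1}}c^{-1}$. We get $B_{n+1}$ and $y_{n+1}$ with $w_{y_{n+1}} \in w_{x_{n+1}}\,c^{-1}V'$. It follows that
\[ w_{y_{n+1}}\,c \in w_{x_{n+1}}\,G^0_{A_{n+1}}, \]
which is Condition (b) for $n+1$. The other conditions hold by the construction.

Fix $\sigma \in 2^\NN$. By Conditions (a), (c) and (d), the sequences $x^k_n(\sigma \rest n)$ and $y^k_n(\sigma \rest n)$ converge in $\Sym(M)$, and hence in $G$. Denote their limits by $x^k(\sigma)$ and $y^k(\sigma)$, so that $x,y$ are now systems over $2^\NN$. Put $c(\sigma,\sigma)=1$, and $c(\sigma,\tau)=g_{\delta(\sigma,\tau)}$ for $\sigma \neq \tau$. The sequence $c_n(\sigma \rest n,\tau \rest n)$ is eventually equal to $c(\sigma,\tau)$. Passing to the limit in Condition (b), we obtain
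\[ c(\sigma,\tau)=w_y(\sigma,\tau)^{-1}w_x(\sigma,\tau). \]
The two middle factors of this product depend only on $\tau$. After merging them, we have
\begin{equation}
\label{eq:thirteen}
c(\sigma,\tau)=z^{13}(\tau)\,z^{12}(\sigma)\,z^{11}(\tau) \cdots z^2(\sigma)\,z^1(\tau)
\end{equation}
for certain maps $z^k:2^\NN \rightarrow G$, and all $\sigma,\tau \in 2^\NN$.

Put $p^0(\sigma)=1$ and $p^k(\sigma)=z^k(\sigma) \cdots z^1(\sigma)$. Taking $\tau=\sigma$ in (\ref{eq:thirteen}), we see that $p^{13}(\sigma)=1$ for every $\sigma$. Substituting $z^k=p^k(p^{k-1})^{-1}$ into (\ref{eq:thirteen}) gives the required formula.
\end{proof}

\begin{theorem}
\label{th:main}
Let $G$ be a Roelcke precompact, $G$-finite, closed subgroup of $\Sym(M)$ with the Hrushovski property. Then
\begin{enumerate}
\item every subgroup of $G$ of index less than $2^{\aleph_0}$ is open,
\item $G$ is Steinhaus with exponent $24$, so every homomorphism from $G$ into a separable topological group is continuous,
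\item if $G$ is the union of sets $W_0 \subseteq W_1 \subseteq \ldots$, then $G=W_n^{49}$ for some $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove Point (1). Suppose that $H$ has index less than $2^{\aleph_0}$ and is not open. Apply Theorem \ref{th:cantor} with $N_n=H$ for all $n$. There are fewer than $2^{\aleph_0}$ sequences of twelve cosets of $H$, so there exist $\sigma \neq \tau$ with $p^k(\sigma)H=p^k(\tau)H$ for all $k$. Then every $d_k$ belongs to $H$, and so does $g_{\delta(\sigma,\tau)}$, a contradiction.

For Point (2), let $W$ be symmetric, and let $G$ be covered by countably many left translates of $W$. Suppose that $W^{24}$ is not a neighborhood of the identity, and apply Theorem \ref{th:cantor} with $N_n=W^{24}$. There exist $\sigma \neq \tau$ such that, for each $k$, the elements $p^k(\sigma)$ and $p^k(\tau)$ lie in one translate of $W$. Then $d_k^{\pm 1} \in W^2$ for all $k$, so $g_{\delta(\sigma,\tau)} \in W^{24}$, a contradiction.

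For Point (3), we may replace $W_n$ with $W_n \cap W_n^{-1}$, and so assume that each $W_n$ is symmetric. Suppose that none of the sets $N_n=W_n^{24}$ is a neighborhood of the identity, and apply Theorem \ref{th:cantor}. There is $l$ such that infinitely many $\sigma$ satisfy $p^k(\sigma) \in W_l$ for all $k$. Two of these sequences have $n=\delta(\sigma,\tau) \geq l$, and then $g_n \in W_l^{24} \subseteq N_n$, a contradiction. Therefore some $W_n^{24}$ contains an open subgroup $V$. We have $G=VKV$ for a finite $K$. Increasing $n$, we may assume that $K \subseteq W_n$, and then $G=W_n^{49}$.
\end{proof}

\section{Applications of Theorem \ref{th:main}}

\begin{corollary}
\label{co:cat}
Let $M$ be a countable, $G$-finite, $\omega$-categorical structure with the Hrushovski property. Then $\Aut(M)$ has the small index property, the automatic continuity property and the Bergman property, and it has only one Polish group topology.
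\end{corollary}

\begin{proof}
Only the last assertion needs an argument. The identity map from $\Aut(M)$ to the same group with any other Polish group topology is continuous. By the open mapping theorem, it is a homeomorphism.
\end{proof}

The small index property and automatic continuity pass from an open subgroup to the whole group. So for these two properties it is enough that the hypotheses hold after naming finitely many constants.

\begin{corollary}
\label{co:prod}
Let $G_n \leq \Sym(M_n)$, $n \in \NN$, satisfy the hypotheses of Theorem \ref{th:main}, and suppose that no $G_n$ has a proper open subgroup of finite index. Then $\prod_n G_n$, acting on the disjoint union of the sets $M_n$, satisfies the hypotheses, and hence the conclusions, of Theorem \ref{th:main}.
\end{corollary}

\begin{proof}
A finite set $A$ meets only finitely many $M_n$, so Roelcke precompactness and the Hrushovski property are checked in finitely many coordinates. An open subgroup of finite index in the stabilizer of $A$ contains each of the groups $(G_n)^0_{A \cap M_n}$. Being closed, it contains their product. This product is open and has finite index in the stabilizer of $A$, because $(G_n)^0_\emptyset=G_n$.
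\end{proof}

Let $R$ be the random graph, and let $\mathcal{T}$ be the set of all triples of vertices of $R$ that span an odd number of edges. The structure $(R,\mathcal{T})$ is the \emph{generic two-graph}. It is the Fra\"{\i}ss\'e limit of the class of finite two-graphs, and it has the Hrushovski property by \cite{EHKN}. Its automorphism group $J$ is $2$-transitive, and the stabilizer of a vertex acts on the remaining vertices as the automorphism group of a random graph.

\begin{corollary}
\label{co:two}
The group $J^\NN$ has the small index property, the automatic continuity property and the Bergman property. No open subgroup $V \leq J^\NN$ has a dense orbit under the diagonal conjugation action on $V^2$. In particular, no open subgroup of $J^\NN$ has ample generics.
\end{corollary}

\begin{proof}
It is well known that pointwise stabilizers of finite sets in the automorphism group of the random graph have no proper open subgroups of finite index. Thus the same holds for $J_A$ whenever $A \neq \emptyset$. It holds for $J$ as well, because a $2$-transitive group on an infinite set is generated by its point stabilizers. So Corollary \ref{co:prod} applies.

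Every open subgroup of $J^\NN$ is mapped onto $J$ by all but finitely many coordinate projections. Therefore it suffices to show that $J$ has no dense diagonal conjugacy class in $J^2$. Fix distinct vertices $v_0,v_1,v_2,v_3$ such that an odd number of the pairs $v_0v_1$, $v_1v_2$, $v_2v_3$, $v_3v_0$ are edges of $R$. By $2$-transitivity, the open set
\[ O=\{(f,g) \in J^2: f.(v_0,v_1)=(v_1,v_2), \ g.(v_2,v_3)=(v_3,v_0) \} \]
is non-empty. A dense diagonal conjugacy class would meet both $O$ and the square of a point stabilizer, so some $(f,g) \in O$ would have a common fixed vertex $v$. Clearly $v$ is distinct from all $v_i$. The triples $\{v,v_0,v_1\}$ and $\{v,v_1,v_2\}$ then span numbers of edges of the same parity, and so do $\{v,v_2,v_3\}$ and $\{v,v_3,v_0\}$. The sum of these four numbers is even. But every edge at $v$ is counted twice in this sum, so the sum is odd by the choice of the $v_i$. This is a contradiction.
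\end{proof}

\section{Removing the hypotheses}

The third group below comes from the example of a non-$G$-compact theory in \cite{CLPZ}. It has many elements that are not strong in the sense of Lascar, so it does not contradict his conjecture.

\begin{proposition}
\label{pr:sharp}
For any two of the properties of being Roelcke precompact, being $G$-finite, and having the Hrushovski property, there is a closed permutation group of a countable set that has these two properties, and has a proper dense subgroup of countable index.
\end{proposition}

\begin{proof}
The group $(\ZZ/2\ZZ)^\NN$ acting on $\NN \times \ZZ/2\ZZ$ is Roelcke precompact and has the Hrushovski property. The group $(\QQ/\ZZ)^\NN$ acting on $\NN \times \QQ/\ZZ$ has the Hrushovski property because $\QQ/\ZZ$ is locally finite, and it is $G$-finite because stabilizers of finite sets are divisible. In both cases, the quotient by the direct sum is a non-trivial abelian group, so it has a non-trivial homomorphism into $\QQ/\ZZ$. Its kernel gives the required subgroup.

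For $n \geq 2$, let $C_n$ be the automorphism group of the set $\QQ/n\ZZ$ equipped with the cyclic order and the translation by $1$. Each $f \in C_n$ is induced by an increasing bijection $\tilde f$ of $\QQ$ that commutes with the translation by $1$, and $\tilde f$ is unique up to adding a multiple of $n$. The stabilizer of a non-empty finite set in $C_n$ is a finite power of $\Aut(\QQ,<)$, so it has no proper open subgroups of finite index. The subgroup generated by point stabilizers is transitive, hence equal to $C_n$. Thus $C_n$ has no proper open subgroups of finite index either. Also, $C_n$ has finitely many orbits on tuples of each length. As in the proof of Corollary \ref{co:prod}, the group $C=\prod_n C_n$ is Roelcke precompact and $G$-finite.

Fix a non-principal ultrafilter $\mathcal{U}$ on $\NN$, and define $\theta:C \rightarrow \RR/\ZZ$ by
\[ \theta\big((f_n)_n\big)=\lim_{\mathcal{U}} \big(\tilde f_n(0)/n+\ZZ\big). \]
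Since $|\tilde f \tilde g(0)-\tilde f(0)-\tilde g(0)| \leq 1$ for all $f,g \in C_n$, the map $\theta$ is a homomorphism. It vanishes on the direct sum of the groups $C_n$, which is dense in $C$, and it takes the value $1/2$ on the sequence of translations by $n/2$. As $\QQ/\ZZ$ is divisible, its identity map extends to a homomorphism $\RR/\ZZ \rightarrow \QQ/\ZZ$. The kernel of the composition of this homomorphism with $\theta$ is a proper dense subgroup of countable index.
\end{proof}

\end{document}
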